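\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\simq}{\sim_{\mathbb Q}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\svar}{svar}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
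\DeclareMathOperator{\Hom}{Hom}

\title{The moduli part without perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the moduli part of a fibration in log canonical good minimal models is abundant on every subvariety, has no stable base points on klt fibres, and is semi-ample after reduction modulo $p$. We also compute its Iitaka dimension. Each item of the Filipazzi--Spicer form of Shokurov's conjecture fails as stated, and we prove a corrected form of each without assuming local stability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f\colon (X,B)\to Z$ be a generically log canonical (GLC) fibration. Thus $f$ is a contraction of normal projective varieties of positive relative dimension, $B\geq 0$, and the generic fibre of $(X,B)$ is log canonical. The log canonical thresholds over the prime divisors of $Z$ define a discriminant $B_Z$, and
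\[
M\coloneqq K_X+B-f^*(K_Z+B_Z)
\]
is the moduli part of \cite{Sho,ACSS}. If $f$ is LC trivial, then $M$ is semi-ample on a high model, by the theorem of Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT}. Examples of Keel \cite[\S~3]{Kee99} show that this is false for other fibrations. Shokurov \cite[Conjecture 1]{Sho} proposed to restore semi-ampleness by adding a small multiple of a polarisation of the moduli space of the fibres. Filipazzi and Spicer gave this proposal the following form.

\begin{conjecture}[{\cite[Conjecture 1.1]{FS}}]\label{conj}
Let $(X/Z,B)$ be log canonical, BP stable and of maximal moduli, with $M$ nef over $Z$. Put $\lambda_m\coloneqq\det f_*\OO_X(mM)$. Then
\begin{enumerate}
\item $\lambda_m$ is semi-ample for $m\gg0$;
\item $M+\epsilon f^*c_1(\lambda_m)$ is semi-ample for $m\gg0$ and $\epsilon\in\QQ_{>0}$; and
\item $\kappa(M)\geq\kappa(X/Z,B)+\var(X/Z,B)$.
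\end{enumerate}
\end{conjecture}

The main theorem of Filipazzi and Spicer \cite[Theorem 1.5]{FS}, which is unconditional by \cite{BFMT}, gives items (1) and (2) for locally stable families whose general fibre has a good minimal model. For fibres with a good minimal model, item (3) was proven by Kawamata \cite{Kaw85a} for canonical fibres without boundary, by Ambro \cite{Amb05} for klt fibres of Kodaira dimension $0$, by Kov\'acs--Patakfalvi and Patakfalvi--Xu \cite{KP17,PX17} for stable families, and in \cite[Theorem 1.2]{FS} for klt general fibre and $\dim Z=1$.

Our aim is to remove from \cite[Theorem 1.5]{FS} both the local stability and, as far as Keel's examples allow, the perturbation. We call a GLC fibration a {\bf good $(*)$-model} if it is equidimensional, it satisfies Property $(*)$ of \cite{ACSS}, and $K_X+B$ is semi-ample over $Z$. Every GLC fibration whose general fibre has a good minimal model is birational to a good $(*)$-model, and these models satisfy the hypotheses of Conjecture~\ref{conj}; see \S~\ref{s_star}. A good $(*)$-model becomes locally stable after a finite base change $r\colon W\to Z$ and normalisation. We say that the fibre over $r(w)$ has {\bf klt reduction} if the new fibre over $w$ is klt.

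Our main theorem concerns $M$ itself.

\begin{theorem}\label{thm_main}
Let $f\colon(X,B)\to Z$ be a good $(*)$-model with moduli part $M$.
\begin{enumerate}
\item $M$ is nef, and $\kappa(M|_V)=\nu(M|_V)$ for every subvariety $V\subset X$.
\item The pairs of points joined by a chain of $M$-trivial curves form a closed subset of $X\times X$.
\item $M$ is semi-ample modulo $p$: if $X$ and $M$ are spread out over a finitely generated ring $A\subset\CC$, then $M_s$ is semi-ample for every closed point $s$ of a dense open subset of $\Spec A$.
\item The stable base locus of $M$ meets no fibre with klt reduction. In particular, $M$ is semi-ample if all fibres have klt reduction.
\item If $\dim Z=1$ and the generic fibre is klt, then $M$ is semi-ample.
\end{enumerate}
\end{theorem}

Items (1)--(3) also hold for $K_{X/Z}+B$ on any stable family over a reduced projective base, see Theorem~\ref{thm_modp}. For large $p$, this extends to all dimensions Keel's theorem \cite{Kee99} that the relative dualising sheaf of the universal stable curve is semi-ample in characteristic $p$. In characteristic $0$ the quotient by the relation in (2) need not exist, even as an analytic space (Example~\ref{ex_keel}). Neither hypothesis in (5) can be dropped.

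Without local stability, items (1) and (2) of Conjecture~\ref{conj} are false, already for a surface fibred over $\PP^1$ (Example~\ref{ex_det}). The reason is that $\lambda_m$ ignores the multiplicities of the fibres. We replace it by the {\bf parabolic determinant}
\[
\Lambda_m\coloneqq\int_0^1c_1\big(f_*\OO_X(mM+\lfloor tf^*B_Z\rfloor)\big)\,dt\ \in\ \Pic(Z)\otimes\QQ .
\]
The integrand is a step function with rational jumps. In the locally stable case $f^*B_Z$ is reduced, and $\Lambda_m=c_1(\lambda_m)$. The next result is deduced from \cite{FS,BFMT} by a covering argument.

\begin{theorem}\label{thm_par}
Let $f\colon(X,B)\to Z$ be a good $(*)$-model and let $m>0$ be sufficiently divisible. Then
\begin{enumerate}
\item $\Lambda_m$ is semi-ample;
\item $M+\epsilon f^*\Lambda_m$ is semi-ample for every $\epsilon\in\QQ_{>0}$; and
\item $M$ and $\Lambda_m$ are compatible with surjective base change.
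\end{enumerate}
\end{theorem}

Item (3) of Conjecture~\ref{conj} fails for log canonical fibres. The underlying phenomenon was found by Bernasconi, Filipazzi, Patakfalvi and Tsakanikas \cite{BFPT}; see Example~\ref{ex_var} for a simple instance. To correct the statement, take a dlt model of the geometric generic fibre, and a stratum which is minimal among those dominating its ample model. This is a {\bf source} in the sense of Koll\'ar \cite{Kol16}. We write $\svar(X/Z,B)$ for its variation, see Definition~\ref{def_var}.

\begin{theorem}\label{thm_var}
Let $f\colon(X,B)\to Z$ be a good $(*)$-model. Then
\[
\kappa(M)=\nu(M)=\kappa(X/Z,B)+\svar(X/Z,B),
\]
and $\kappa(\Lambda_m)=\svar(X/Z,B)\leq\var(X/Z,B)$ for $m$ sufficiently divisible. In particular, if the generic fibre is klt, then item (3) of Conjecture~\ref{conj} holds, with equality, over a base of any dimension.
\end{theorem}

Theorem~\ref{thm_main} can also be read as a statement about foliations.

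\begin{corollary}\label{cor_fol}
Let $(\mathcal F,B)$ be a log canonical foliated pair on a normal projective variety, with $\mathcal F$ algebraically integrable and $K_{\mathcal F}+B$ nef. Assume abundance for log canonical pairs whose dimension is the rank of $\mathcal F$. Then $K_{\mathcal F}+B$ is abundant on every subvariety and is semi-ample modulo $p$.
\end{corollary}

\begin{remark}
Item (2) of Conjecture~\ref{conj} forces the general fibre to be a good minimal model, so our assumption on the fibres is necessary. A proof of log abundance has been announced in \cite{OAI}; we do not use it. We do not treat real coefficients, nor the effective part of \cite[Conjecture 1]{Sho}.
\end{remark}

The key point in Theorem~\ref{thm_main} is item (2). We attach to each point of $X$ a \emph{pointed source}. We show that it is constant along $M$-trivial curves, including at the degenerate fibres. Conversely, $M$ is numerically trivial on any subvariety on which the pointed source is constant along a Zariski dense set. Item (3) then follows from items (1) and (2) and two theorems of Keel. No minimal model theory in positive characteristic is needed.

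For LC trivial fibrations, the reduction to the source is due to Fujino and Gongyo \cite{FG14}, and an analogue of item (2) is a step in \cite{BFMT}. The comparison with stable families in \S~\ref{s_comparison} is taken from \cite{FS}.

\section{Preliminaries}

The ground field is $\CC$ unless we say otherwise, and we use the Lefschetz principle freely. Varieties are irreducible and, apart from their open subsets, projective. Divisors have rational coefficients and boundaries are effective. An {\bf alteration} is a generically finite surjection from a smooth variety. The {\bf strata} of a dlt pair are its log canonical centres and the variety itself. We often omit pull-backs from the notation, and we write line bundles additively.

\subsection{Nef divisors}

We write $\mathbf B(N)$ for the stable base locus of $N$. A surjection $\pi$ of normal varieties preserves $\kappa$ and $\nu$, and $\mathbf B(\pi^*N)=\pi^{-1}\mathbf B(N)$. In any characteristic, $N$ is semi-ample if $\pi^*N$ is. The Iitaka dimension on a subvariety is computed on its normalisation.

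A nef divisor $N$ on $V$ is {\bf abundant} if $\kappa(N)=\nu(N)$. By \cite[Proposition 2.1]{Kaw85b}, there are then a resolution $\pi\colon V'\to V$ and a contraction $h\colon V'\to P$ onto a smooth variety such that
\begin{equation}\label{eq_abundant}
\pi^*N\simq h^*N_P,\qquad N_P\text{ nef and big}.
\end{equation}

Let $N$ be a nef $\QQ$-line bundle on a reduced projective scheme. Following Keel, two points are {\bf $N$-equivalent} if they are joined by a (possibly empty) chain of irreducible curves of $N$-degree $0$. This relation is {\bf bounded} if chains of bounded length suffice. The phrase {\bf semi-ample modulo $p$} has the meaning given in Theorem~\ref{thm_main}(3); it does not depend on the spreading out.

\begin{theorem}[Keel]\label{thm_keel}
Let $N$ be a nef $\QQ$-line bundle on a reduced projective scheme $W$ over $\ol{\mathbb F}_p$. Then $N$ is semi-ample in each of the following cases:
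\begin{enumerate}
\item $W$ is a variety, $N\simq A+E$ with $A$ ample and $E\geq0$, and $N|_{\Supp E}$ is semi-ample;
\item $N$ is semi-ample on the normalisation of $W$, and $N$-equivalence is bounded and is a closed subset of $W\times W$.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite[Theorem 0.2]{Kee99} for (1). See \cite[Theorem 2.2]{Kee03} and the lemmas following it for (2).
\end{proof}

\subsection{Good families}\label{s_good}

We refer to \cite[Chapter 4]{Kol23} for locally stable and stable families.

\begin{definition}
A {\bf good family} is a projective locally stable morphism $f\colon(X,B)\to Z$ to a reduced projective scheme such that $M\coloneqq K_{X/Z}+B$ is $f$-semi-ample. It is {\bf normal} if $Z$ is a smooth variety, $X$ is normal and $f$ is a contraction.
\end{definition}

Good families are preserved by reduced base change. The base change of a normal good family to a smooth variety is normal as soon as one of its fibres is normal.

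Suppose that $Z$ is smooth. By \cite[Theorem 4.54 and Corollary 4.55]{Kol23}, $f$ is locally stable if and only if $(X,B+f^*H)$ is slc for every reduced snc divisor $H$. Over a neighbourhood of $z$, it is enough to test one $H$ having $z$ as a stratum. It follows that the log canonical centres of a good family dominate $Z$. By adjunction, it also follows that its normalisation (with the conductor), any dlt modification of the latter, and any stratum of that modification (with the different) are good families over $Z$. Their Stein factorisations are \'etale over $Z$, since they are flat with reduced fibres.

For a normal good family we always write
\[
X\xrightarrow{\ c\ }Y\xrightarrow{\ g\ }Z,\qquad M\simq c^*L,\qquad k\coloneqq\dim Y-\dim Z,
\]
where $Y$ is the relatively ample model and $L$ is $g$-ample. For $m$ sufficiently divisible we put $\EE_m\coloneqq f_*\OO_X(mM)=g_*\OO_Y(mL)$ and $\lambda_m\coloneqq\det\EE_m$. By \cite[Theorem 4.5]{FS}, $g$ is flat with reduced fibres, $Y_z$ is the ample model of $(X_z,B_z)$, the sheaf $\EE_m$ is locally free, and both $Y$ and $\EE_m$ commute with base change.

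We will use the following results from the moduli theory of stable pairs.

\begin{theorem}\label{thm_stable}\leavevmode
\begin{enumerate}
\item An isomorphism between two stable families over a dense open subset of a normal base extends over the whole base.
\item Let a stable family over a dense open subset of a variety $Z$ be given. After an alteration of $Z$, it is pulled back, along a surjection $Z\to T$, from a stable family $(\mathcal Y,\mathcal D)\to T$ over a normal variety whose moduli map is finite.
\item For such a family, $\mathcal L\coloneqq K_{\mathcal Y/T}+\mathcal D$ is nef, and the determinant of the push-forward of $m\mathcal L$ is ample for $m$ sufficiently divisible.
\item If a stable family over a smooth variety has normal general fibre and generically finite moduli map, then its relative log canonical divisor is big.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1)--(3) see \cite{Kol23}, \cite{Fuj18} and \cite[\S\S~6--7]{KP17}. Item (4) is \cite[Proposition 2.15]{PX17}.
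\end{proof}

\subsection{Comparison with stable families}\label{s_comparison}

The material of this subsection is contained in \cite[Proposition 4.4 and proof of Theorem 4.6]{FS}. We need it in a more precise form than is stated there, so we include proofs.

\begin{lemma}\label{lem_neg}
Let $(Y,\Delta)$ and $(\ol Y,\ol\Delta)$ be pairs over a smooth variety $Z$ which are crepant birational over a dense open subset of $Z$. Assume that $Y\to Z$ is equidimensional, that $(\ol Y,\ol\Delta)\to Z$ is locally stable, and that $K_{\ol Y}+\ol\Delta$ is nef over $Z$. If $p$ and $q$ are the projections from the normalised graph, then
\[
\Theta\coloneqq p^*(K_Y+\Delta)-q^*(K_{\ol Y}+\ol\Delta)\geq0 .
\]
In particular, two normal good families which are crepant birational over the generic point of $Z$ are crepant birational.
\end{lemma}

\begin{proof}
A vertical prime divisor $E\subset Y$ dominates a prime divisor $P\subset Z$. Over the generic point of $P$, the pair $(\ol Y,\ol\Delta)$ remains log canonical after adding the pull-back of $P$. Hence $a(E,\ol Y,\ol\Delta)\geq0$. The coefficient of $E$ in $p_*\Theta$ is this discrepancy plus the coefficient of $E$ in $\Delta$, so $p_*\Theta\geq0$. As $-\Theta$ is $p$-nef, the negativity lemma applies.
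\end{proof}

Let $f$ be a normal good family. Let $B_Y\geq0$ and $\mathbf J$ be the discriminant and the moduli b-divisor of the LC trivial fibration $c$. On a high resolution $Y'\to Y$, the b-divisor $\mathbf J$ descends and $\mathbf J_{Y'}$ is semi-ample, by \cite[Theorem 1.5]{BFMT}. A {\bf general boundary} on $Y$ is a divisor $\Delta=B_Y+D$, where $nD$ is the push-forward of a general member of a free system $|n\mathbf J_{Y'}|$ with $n\geq2$. It satisfies $L\simq K_{Y/Z}+\Delta$.

\begin{lemma}\label{lem_boundary}
Fix $z\in Z$. A general boundary $\Delta$ has the following properties.
\begin{enumerate}
\item $(Y,\Delta)$ is log canonical. Its log canonical centres are the images of those log canonical centres of $(X,B)$ which do not dominate $Y$.
\item $(Y,\Delta)\to Z$ is stable over a neighbourhood of $z$.
\item If $X_z$ is normal, then so is $Y_z$, and $\Nklt(Y_z,\Delta_z)\subset c(\Nklt(X_z,B_z))$.
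\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from inversion of adjunction for LC trivial fibrations \cite[Theorem 3.1]{Amb04}, \cite{FG14}, and Bertini's theorem on $Y'$. Let $H$ be a reduced snc divisor having $z$ as a stratum. The same argument proves (1) for the pairs $(X,B+f^*H)$ and $(Y,\Delta+g^*H)$, and this gives (2). If $X_z$ is normal, then so is its ample model $Y_z$. By adjunction and its inversion, the non-klt locus of $X_z$ (resp.\ $Y_z$) is the union of the log canonical centres of $(X,B+f^*H)$ (resp.\ $(Y,\Delta+g^*H)$) strictly contained in it. This gives (3).
\end{proof}

\begin{proposition}\label{prop_compare}
Let $f$ be a normal good family. Choose finitely many general boundaries $\Delta_i$ and non-empty open sets $U_i$ covering $Z$ such that $(Y,\Delta_i)$ is stable over $U_i$. After base change by an alteration of $Z$, there are surjections $Z\to T_i$ and stable families $(\mathcal Y_i,\mathcal D_i)\to T_i$ with finite moduli map, whose pull-backs $\ol Y_i\to Z$ agree with $(Y,\Delta_i)$ over $U_i$. Let $\ol L_i$, $\ol\EE_{i,m}$ and $\ol\lambda_{i,m}$ be the objects attached to $\ol Y_i\to Z$. Then
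\begin{enumerate}
\item on the normalised graph of $Y\dashrightarrow\ol Y_i$ we have $L\simq\ol L_i+\Theta_i$, where $\Theta_i\geq0$ lies over $Z\setminus U_i$; and
\item for $m$ sufficiently divisible there is an inclusion $\ol\EE_{i,m}\subset\EE_m$ which is an equality over $U_i$. Its determinant gives $\lambda_m\sim\ol\lambda_{i,m}+G_i$, where $G_i\geq0$ is supported in $Z\setminus U_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
The alteration and the stable families come from Theorem~\ref{thm_stable}(2). The smooth locus of $g$ is dense in every fibre, and its complement has codimension at least $2$ in the generic fibre. So its complement has codimension at least $2$ in $Y$, also after the alteration. We pull back $\Delta_i$ on this locus and take the closure. The result is effective, and the relation $L\simq K_{Y/Z}+\Delta_i$ persists. Now (1) is Lemma~\ref{lem_neg}, and (2) follows by pushing forward.
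\end{proof}

\begin{corollary}[\cite{FS,BFMT}]\label{cor_FS}
For a normal good family, $M$ is nef. Moreover, $\lambda_m$ and $M+\epsilon f^*\lambda_m$ are semi-ample for $m$ sufficiently divisible and $\epsilon\in\QQ_{>0}$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm_stable}(3), $\ol L_i$ is nef, while $\ol\lambda_{i,m}$ and $\ol L_i+\epsilon\ol\lambda_{i,m}$ are pull-backs of ample divisors. The claims follow from Proposition~\ref{prop_compare}, because the $U_i$ cover $Z$.
\end{proof}

By resolving the base and normalising, we see that $M$ is nef for every good family.

\subsection{Pointed sources}\label{s_sources}

A {\bf pointed pair} $(F,B_F,y)$ consists of a log canonical pair with $K_F+B_F$ semi-ample, and a closed point $y$ of its ample model. Two pointed pairs are {\bf equivalent} if there is a crepant birational map between them such that the induced isomorphism of ample models matches the points.

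\begin{definition}
Let $(F,B_F,y)$ be a pointed pair. On a crepant dlt model of $(F,B_F)$, choose a stratum $S$ which is minimal among those whose image contains $y$, and let $B_S$ be the different. Choose a point $\tilde y$ over $y$ in the ample model of $(S,B_S)$. The {\bf pointed source} $I(F,B_F,y)$ is the equivalence class of $(S,B_S,\tilde y)$. If $x\in F$ maps to $y$, we also denote it by $I(F,B_F,x)$.
\end{definition}

\begin{lemma}\label{lem_source}
The pointed source is well defined, and depends only on the equivalence class of $(F,B_F,y)$. If $D$ is the normalisation of a component of $\lfloor B_F\rfloor$, with different $B_D$, and $x'\in D$ maps to $x\in F$, then $I(D,B_D,x')=I(F,B_F,x)$.
\end{lemma}

\begin{proof}
This is a reformulation of results of Koll\'ar. By \cite[Theorem 10]{Kol16}, the possible strata $S$ have a common image $W$ in the ample model, and they are crepant birational over $W$. Moreover, $W$ is the smallest image of a stratum which contains $y$. The same theorem, applied on \'etale neighbourhoods of $y$, shows that $W$ is unibranch at $y$. The class of $(S,B_S)$ over $W$ does not depend on the dlt model, see \cite[8 and Definition 18]{Kol16}.

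The ample model of $(S,B_S)$ is the Stein factorisation $\widetilde W$ of $S\to W$. By \cite[Proposition 19]{Kol16}, $\widetilde W$ is Galois over the normalisation of $W$, and each Galois automorphism is induced by a crepant birational self-map of $(S,B_S)$. The Galois group is transitive on the points over $y$, so the choice of $\tilde y$ does not matter.

For the last claim we may assume that $(F,B_F)$ is dlt. Let $S\subset D$ compute $I(D,B_D,x')$. By \cite[Corollary 11(3)]{Kol16} and minimality, the image of $S$ is contained in $W$, hence equal to it. By \cite[Corollary 11(2)]{Kol16}, $S$ is minimal among the strata of $F$ which dominate $W$. So $S$ also computes $I(F,B_F,x)$.
\end{proof}

Now let $(F,B_F)$ be slc, with $K_F+B_F$ semi-ample. Two points of the normalisation with the same image $x\in F$ are related by a chain of identifications made by the gluing involution of the normalised conductor. This involution preserves the different, see \cite[Propositions 5.3 and 5.12]{Kol13}. By Lemma~\ref{lem_source}, all the preimages of $x$ therefore have the same pointed source, which we call $I(F,B_F,x)$. For a good family and $x\in X_z$ we put
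\[
I(x)\coloneqq I(X_z,B_z,x).
\]
By definition, $I$ is compatible with base change and with normalisation of $X$ over a smooth base.

\begin{lemma}\label{lem_I}
For a normal good family, $I(x)$ depends only on $c(x)$, so $I$ is a function on $Y$. This function is the same for two normal good families which are crepant birational over $Z$. If $D$ is a component of $\lfloor B\rfloor$ and $(X,B)$ is dlt, then the function $I$ of the good family $D\to Z$ is the restriction of that of $X\to Z$.
\end{lemma}

\begin{proof}
Let $z=f(x)$, and let $H$ be the sum of $\dim Z$ general hypersurface sections of high degree through $z$. Then $(X,B+f^*H)$ is log canonical and has ample model $Y$. Applying the last part of Lemma~\ref{lem_source} once for each component of $H$, we get
\[
I(x)=I(X,B+f^*H,x).
\]
The same formula holds for $D\to Z$. All the claims now follow from Lemma~\ref{lem_source}.
\end{proof}

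The next lemma reduces questions about a subvariety of $X$ to questions about a section through klt points.

\begin{lemma}\label{lem_reduction}
Let $f\colon(X,B)\to Z$ be a good family and let $V\subset X$ be a subvariety. Then there are an alteration $\phi\colon V'\to V$, a normal good family $X'\xrightarrow{c'}Y'\to V'$ and a section $\sigma\colon V'\to Y'$ such that
\begin{enumerate}
\item $\sigma^*L'\simq\phi^*M$;
\item $I(\sigma(v))=I(\phi(v))$ for every $v\in V'$; and
\item $\sigma(V')\not\subset c'(\Nklt(X',B'))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the relative dimension. The base change of $f$ to a resolution of $V$ has a tautological section. Normalise the total space. After an alteration of the base, the section lifts to the base change of this normalisation, and we take the connected component $X'$ containing it. Its Stein factorisation is \'etale and has a section, so $X'\to V'$ is a normal good family. Composing the section with $c'$ gives a section $\sigma$ satisfying (1) and (2).

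Suppose that (3) fails; the relative dimension is then positive. On a dlt modification of $(X',B')$, there is a component $D$ of the reduced boundary whose image in $Y'$ contains $\sigma(V')$. Choose a subvariety $V''\subset D$ which maps generically finitely onto $\sigma(V')$. By Lemma~\ref{lem_I}, it suffices to apply the inductive hypothesis to the good family $D\to V'$ and to $V''$.
\end{proof}

\section{Property $(*)$ pairs and the parabolic determinant}\label{s_star}

Recall from \cite[Definition 2.13]{ACSS} that $(X/Z,B)$ has Property $(*)$ if the following two conditions hold. First, the vertical part of $B$ is the reduced preimage of a reduced divisor $\Sigma$, with $(Z,\Sigma)$ log smooth. Second, $(X,B+f^*H)$ is log canonical over any open set on which $\Sigma+H$ is reduced and snc, where $H\geq 0$. In this case $B_Z=\Sigma$.

Given a GLC fibration whose general fibre has a good minimal model, take an equidimensional toroidal model over a smooth base. As boundary, take the strict transform of the horizontal part of $B$, plus the horizontal exceptional divisors, plus the vertical toroidal boundary. A minimal model program over the base then produces a good $(*)$-model, by \cite[Theorem 2.2, Propositions 2.16 and 2.18]{ACSS} and \cite[Lemma 2.6]{FS}. Such models are BP stable and have maximal moduli, see \cite{ACSS} and \cite[Theorem 4.7]{FS}.

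Let $f$ be a good $(*)$-model. By \cite[Proposition 3.5]{FS}, there is a finite Galois cover $r\colon W\to Z$, with $W$ smooth, such that the normalisation $X_W$ of $X\times_ZW$, with the induced horizontal boundary, is a normal good family $f_W\colon X_W\to W$. Moreover, if $s\colon X_W\to X$ is the projection, then
\begin{equation}\label{eq_cover}
s^*M\simq M_W\coloneqq K_{X_W/W}+B_{X_W}.
\end{equation}

\begin{lemma}\label{lem_par}
For $m$ sufficiently divisible, $r^*\Lambda_m\simq\det f_{W*}\OO_{X_W}(mM_W)$.
\end{lemma}

\begin{proof}
This is the usual dictionary between parabolic and equivariant bundles, cf.\ \cite{Bis97}. Let $G$ be the Galois group, and put
\[
\EE\coloneqq f_{W*}\OO_{X_W}(s^*(mM)),\qquad E_t\coloneqq f_*\OO_X(mM+\lfloor tf^*\Sigma\rfloor)\quad(0\leq t<1).
\]
A prime divisor outside $\Sigma$ has reduced pull-back, so adding it to $\Sigma$ does not change $E_t$. For this computation we may thus assume that $\Sigma$ contains the branch locus of $r$. Since $X=X_W/G$ and $f_W$ is flat with reduced fibres,
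\[
E_t=\big(r_*\EE(\lfloor tr^*\Sigma\rfloor)\big)^G .
\]

Let $P$ be a component of $\Sigma$, with local equation $x$, and pass to the strict henselisation at its generic point. Each branch of $r$ is given by $x=u^e$. On it, $\EE$ has a basis of eigenvectors for the inertia group. We may write this basis as $u^{-a_j}v_j$, with $v_j$ invariant and $0\leq a_j<e$. Then $E_t$ has the basis $x^{-\lfloor t+a_j/e\rfloor}v_j$. Put $w_P\coloneqq\sum_ja_j/e$. As $\int_0^1\lfloor t+a_j/e\rfloor dt=a_j/e$, we obtain
\[
\Lambda_m=c_1(E_0)+\sum_Pw_PP,\qquad c_1(\EE)=r^*c_1(E_0)+\sum_Pw_P\,r^*P.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_par}]
Items (1) and (2) follow from \eqref{eq_cover}, Lemma~\ref{lem_par} and Corollary~\ref{cor_FS}.

Item (3) means the following. Let $\beta\colon Z'\to Z$ be surjective. Let $X'\to Z'$ be a good $(*)$-model whose generic fibre is crepant birational to the base change of that of $f$. Then $\Lambda'_m\simq\beta^*\Lambda_m$ for $m$ sufficiently divisible, and $M'\simq M$ on a resolution of $X'\dashrightarrow X$. To see this, take an alteration of $Z'$ which dominates the covers $W$ and $W'$ of both fibrations. Over it we obtain two normal good families, which are crepant birational by Lemma~\ref{lem_neg}. They have the same moduli part and the same sheaves $\EE_m$, and we conclude by \eqref{eq_cover} and Lemma~\ref{lem_par}.
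\end{proof}

\section{Abundance and base points of the moduli part}

\subsection{Stable pairs}

The following lemma uses a perturbation of the boundary in the style of \cite{KP17,PX17}. It does not require the generic fibre to be klt.

\begin{lemma}\label{lem_key}
Let $g\colon(Y,\Delta)\to Z$ be an equidimensional contraction onto a smooth variety, with $Y$ normal and with log canonical generic fibre. Assume that $L=K_{Y/Z}+\Delta$ is big and $g$-ample. If a subvariety $V\subset Y$ dominates $Z$ and is not contained in $\Nklt(Y,\Delta)$, then $L|_V$ is big.
\end{lemma}

\begin{proof}
Write $L\simq g^*A+\Gamma$ with $A$ ample and $\Gamma\geq0$. Let $\pi\colon\widetilde Y\to Y$ be a log resolution of $(Y,\Delta+\Gamma)$, and write
\[
K_{\widetilde Y}+\widetilde\Delta=\pi^*(K_Y+\Delta)+E,
\]
where $\widetilde\Delta$ and $E$ are effective without common components. Let $S\coloneqq\lfloor\widetilde\Delta^h\rfloor$, where $h$ denotes the horizontal part. Then $V\not\subset\pi(S)$. So, on the generic fibre $Y_\eta$, some Cartier multiple $nL$ has a section $s$ which vanishes on $\pi(S)$ but not on $V$.

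For a rational number $0<t\ll1$, the divisor
\[
\Delta_t\coloneqq\widetilde\Delta^h-\tfrac1nS+t(\pi^*\Gamma)^h
\]
is a klt boundary. Put $N\coloneqq L+t\Gamma\simq(1+t)L-tg^*A$. Since $\pi_*\Delta_t\leq\Delta+t\Gamma$, for $m$ sufficiently divisible we have
\[
\mathcal F\coloneqq(g\circ\pi)_*\OO_{\widetilde Y}\big(m(K_{\widetilde Y/Z}+\Delta_t)\big)\subset g_*\OO_Y(mN).
\]
Over $\eta$ we have $K_{\widetilde Y/Z}+\Delta_t=\pi^*N-\frac1nS+E$. The section $s^{m(1+t)/n}$ vanishes along $S$ to order at least $m/n$, so it belongs to $\mathcal F_\eta$.

The sheaf $\mathcal F$ is weakly positive, by \cite[Theorem 4.13]{Cam04} or \cite[Theorem 1.1]{Fuj17}. That is, given an ample Cartier divisor $H$ on $Z$ and $a>0$, there is $b>0$ such that $(\Sym^{ab}\mathcal F)^{**}\otimes\OO_Z(bH)$ is generated by global sections at $\eta$. This sheaf maps to $g_*\OO_Y(abmN)\otimes\OO_Z(bH)$, which is reflexive because $g$ is equidimensional. The image contains a power of $s$ at $\eta$. Hence some global section of $b(amN+g^*H)$ does not vanish on $V$. Letting $a\to\infty$, we see that $N|_V$ is pseudo-effective.

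Finally, $\delta L+tg^*A$ is ample for $0<\delta\ll1$. So $(1+t+\delta)L\simq N+(\delta L+tg^*A)$ is big on $V$.
\end{proof}

\begin{corollary}\label{cor_key}
Let $(\mathcal Y,\mathcal D)\to T$ be a stable family with finite moduli map, and let $y\in\mathcal Y$ be a klt point of a normal fibre. Then $\mathcal L$ is big on every subvariety through $y$, and $y\notin\mathbf B(\mathcal L)$.
\end{corollary}

\begin{proof}
The klt points of normal fibres form an open set, by inversion of adjunction. So, if $y\in V$, a general point of $V$ is such a point. Make a base change to a resolution of the image of $V$ in $T$. Then $\mathcal L$ becomes big by Theorem~\ref{thm_stable}(4), and Lemma~\ref{lem_key} applies to the strict transform of $V$.

By Nakamaye's theorem, in the form \cite[Theorem 1.4]{Bir17}, the augmented base locus of a nef divisor on a projective scheme is the union of the subvarieties on which it is not big. This locus contains $\mathbf B(\mathcal L)$, and we have shown that it does not contain $y$.
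\end{proof}

\subsection{Arbitrary Kodaira dimension}

\begin{theorem}\label{thm_base}
Let $f$ be a normal good family. If $X_z$ is normal and $y\in Y_z$ is not in $c(\Nklt(X_z,B_z))$, then $y\notin\mathbf B(L)$.
\end{theorem}

\begin{proof}
In Proposition~\ref{prop_compare}, choose $\Delta_1$ to satisfy Lemma~\ref{lem_boundary} at $z\in U_1$. Any preimage of $y$ under the alteration then maps to a klt point of a normal fibre of $\mathcal Y_1\to T_1$. By Corollary~\ref{cor_key} it is not in $\mathbf B(\ol L_1)$. It is not in $\Theta_1$ either, and $L\simq\ol L_1+\Theta_1$.
\end{proof}

\begin{theorem}\label{thm_abundant}
Let $f\colon(X,B)\to Z$ be a good family. Then $M|_V$ is abundant for every subvariety $V\subset X$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem_reduction}, it suffices to treat $N\coloneqq\sigma^*L$, where $\sigma\colon V\to Y$ is a section for a normal good family over $V$ and $\sigma(V)\not\subset c(\Nklt(X,B))$. Apply Proposition~\ref{prop_compare}. After blowing up $V$, the section $\sigma$ lifts to all the normalised graphs, and it induces morphisms $\sigma_i\colon V\to\mathcal Y_i$. We obtain
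\[
N\simq\sigma_i^*\mathcal L_i+\theta_i,\qquad\theta_i\geq0,\qquad\textstyle\bigcap_i\Supp\theta_i=\emptyset .
\]
By Lemma~\ref{lem_boundary}(1), a general point of $\sigma_i(V)$ is a klt point of a normal fibre. So $\mathcal L_i$ is big on every subvariety through such a point, by Corollary~\ref{cor_key}. In particular $\kappa(N)\geq0$.

We may assume that the Iitaka fibration of $N$ is a morphism $h\colon V\to P$. Let $G$ be a very general fibre. Then
\[
\dim\sigma_i(G)=\kappa(\sigma_i^*\mathcal L_i|_G)\leq\kappa(N|_G)=0 .
\]
Thus $N|_G\simq\theta_i|_G$ for every $i$. As $\kappa(N|_G)=0$, the effective divisors $\theta_i|_G$ all coincide. They have no common point, so they vanish, and $N|_G\simq0$.

It follows that an effective divisor $\QQ$-linearly equivalent to $N$ does not dominate $P$. So $h^*A-N$ is $\QQ$-linearly equivalent to an effective divisor for some ample $A$. Both $N$ and $h^*A$ are nef, hence $\nu(N)\leq\nu(h^*A)=\dim P=\kappa(N)$.
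\end{proof}

\section{Isotriviality and variation}

We say that a normal good family is a {\bf family of sources} if $(X,B)$ is klt over the generic point of $Y$. We say that a normal good family over $Z$ is {\bf split} if $Y\cong Y_0\times Z$ over $Z$, and $L$ is $\QQ$-linearly equivalent to the pull-back of an ample divisor $L_0$ on $Y_0$. For a split family we have $\lambda_m\equiv0$.

\subsection{Families over curves}

The first lemma is a version over a non-closed field of Ambro's product theorem, see \cite[\S~4]{Amb05}; compare also \cite[\S~8]{Kol15} and \cite[Lemma 5.3]{FS}. What matters for us is that the cover $C'$ is defined over $\CC$, and that the isomorphism requires no extension of $K$.

\begin{lemma}\label{lem_CY}
Let $C$ be a smooth complex curve and let $K$ be a finitely generated extension of $\CC$. Let $(X,B)\to C_K$ be a contraction of normal $K$-varieties with klt generic fibre and with $K_{X/C_K}+B\simq0$. Let $(F,B_F)$ be the fibre over a point $0\in C(\CC)$. Then there are a finite \'etale cover $(C',0')\to(C,0)$ and an isomorphism
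\[
(F,B_F)\times_KC'_K\cong(X,B)\times_{C_K}C'_K
\]
over $C'_K$ which is the identity over $0'$.
\end{lemma}

\begin{proof}
{\bf Step 1.} We trivialise the family over a finite cover of $C_{\ol K}$.

The discriminant of $X_{\ol K}\to C_{\ol K}$ is effective, its moduli divisor is nef, and their sum is torsion. So the discriminant vanishes, which means that the family is locally stable, and the moduli divisor is torsion. By \cite[Theorem 3.3]{Amb05}, there is a finite cover $C''\to C_{\ol K}$ such that the base change $(X'',B'')$ is isomorphic, over a dense open subset $U\subset C''$, to a product $(G,B_G)\times C''$ with $(G,B_G)$ klt.

This birational map is crepant by Lemma~\ref{lem_neg}. Let $t\in C''$. After adding the fibre over $t$ to the boundary, the only log canonical place of the product is $G\times\{t\}$, whereas every component of $X''_t$ is a log canonical place. So the map is an isomorphism in codimension $1$.

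Let $H$ be an ample Cartier divisor on $X$. The components of $\Pic(G)$ are proper, so the line bundle defined by $H$ on $G\times U$ extends to $G\times C''$. The extension is relatively ample, since its numerical class on the fibres is constant. It differs from the strict transform of $H$ by a combination of fibres. Hence the strict transform of $H$ is Cartier and relatively ample, and our map is an isomorphism.

{\bf Step 2.} We descend the trivialisation.

Let $\mathcal I\to C_K$ be the scheme of isomorphisms from $(F,B_F)$ to the fibres of $(X,B)$ which preserve the numerical class of $H$. It is quasi-projective over $K$. Let $\Gamma$ be the group of automorphisms of $(F,B_F)$ preserving this class. It has finitely many components, and its identity component $A$ is an abelian variety by \cite[Proposition 4.6]{Amb05}. By Step 1, $\mathcal I$ becomes a trivial $\Gamma$-torsor after a faithfully flat base change. So $\mathcal I$ is a $\Gamma$-torsor, smooth and projective over $C_K$.

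Choose an ample line bundle $\mathcal A$ on $\mathcal I$. Define $\phi\colon\mathcal I\to\Pic(A)$ by sending $i$ to the pull-back of $\mathcal A$ under the orbit map $a\mapsto i\circ a$. On each $A$-orbit, $\phi$ is a translate of the isogeny attached to an ample line bundle, hence \'etale. Therefore the fibre of $\phi$ through the point $\mathrm{id}_F\in\mathcal I(K)$ is finite and \'etale over $C_K$. Let $\mathcal J$ be its connected component through $\mathrm{id}_F$.

As $\mathcal J$ has a $K$-point, it is geometrically connected. Finite \'etale covers of $C_{\ol K}$ are defined over $\CC$, so $(\mathcal J_{\ol K},\mathrm{id}_F)\cong(C'_{\ol K},0')$ for some pointed \'etale cover $(C',0')$ of $(C,0)$. An isomorphism of connected pointed covers is unique, so this one descends to $K$. The resulting morphism $C'_K\to\mathcal I$ is the required trivialisation.
\end{proof}

For klt general fibre, the next statement corresponds to \cite[Theorem 5.6]{FS}, which is proven there by other methods.

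\begin{proposition}\label{prop_curve}
Let $f\colon(X,B)\to C$ be a normal good family over a curve, and assume that $L$ is not big. This assumption holds if $Y$ contains an $L$-trivial curve not contained in $c(\Nklt(X,B))$. After a finite base change, the following hold.
\begin{enumerate}
\item The family is split, say $Y=Y_0\times C$.
\item If $f$ is a family of sources, then $(X,B)$ is crepant birational over $Y_0\times C$ to a product $(F,B_F)\times C$. Moreover, every normal fibre of $f$ is crepant birational to $(F,B_F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
An $L$-trivial curve dominates $C$. So the second sentence follows from Lemma~\ref{lem_key}, applied to a general boundary.

Apply Proposition~\ref{prop_compare}. As $L\simq\ol L_1+\Theta_1$, the divisor $\ol L_1$ is not big. By Theorem~\ref{thm_stable}(4), $T_1$ is a point, so $\ol Y_1$ is a product of pairs $(Y_0,\Delta_0)\times C$. On the normalised graph we have
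\[
0=L^{k+1}-\ol L_1^{\,k+1}=\sum_{j=0}^k\Theta_1\cdot L^j\cdot\ol L_1^{\,k-j}.
\]
All the terms are non-negative, so $\Theta_1\cdot(L+\ol L_1)^k=0$. But $L+\ol L_1$ is ample over $C$ and $\Theta_1$ is vertical. Hence $\Theta_1=0$, and $Y=\ol Y_1$. This proves (1).

Suppose that $f$ is a family of sources. By Lemma~\ref{lem_boundary}(1), its log canonical centres map into $\Nklt(Y_0,\Delta_0)\times C$, so none of them dominates $Y_0$. Put $K=\CC(Y_0)$. The generic fibre $X_K$ of $X\to Y_0$, with its map to $C_K$, satisfies the hypotheses of Lemma~\ref{lem_CY}. Choose $0\in C$ general and put $(F,B_F)=(X_0,B_0)$. After an \'etale base change, we obtain a birational map
\[
\psi\colon F\times C\dashrightarrow X
\]
over $Y_0\times C$. It is an isomorphism of pairs over the generic point of $Y_0$, and there it is the identity over $0$.

We check that $\psi$ is crepant. Fix an isomorphism between $\OO_X(mM)$ and the pull-back of $\OO_{Y_0}(mL_0)$. A non-zero rational section $\tau$ of $mL_0$ then gives a rational relative $m$-canonical form $\omega$ on $X$, such that $\operatorname{div}(\omega)+mB$ is the pull-back of $\operatorname{div}(\tau)$. Its restriction $\omega_0$ to $F$ has the same property. Both $\psi^*\omega$ and the pull-back of $\omega_0$ generate the relative $m$-log canonical bundle of $F_K\times_KC_K$ over $C_K$. So their ratio lies in $K^*$. It equals $1$ over $0$, hence everywhere. Thus $\psi$ matches the two forms, and therefore it is crepant.

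Finally, a normal fibre $X_t$ is a log canonical place of $(X,B+X_t)$ dominating $Y_0\times\{t\}$. On the product, the only such place is $F\times\{t\}$. So $\psi$ restricts to a birational map $F\dashrightarrow X_t$, which is crepant by adjunction.
\end{proof}

\subsection{Dense sets of birational fibres}

We now prove a converse. We will apply it to sets of fibres which are only known to be Zariski dense, and which could a priori be countable.

\begin{lemma}\label{lem_hodge}
Consider an LC trivial fibration over a variety $V$ whose general fibre is a klt pair. If the fibres over a Zariski dense set $\Omega\subset V$ are crepant birational to one another, then the moduli b-divisor is torsion.
\end{lemma}

\begin{proof}
Let $d$ be the dimension of the fibres, and let $r$ be the smallest positive integer such that the general fibre has trivial $r$-log canonical bundle. Extract an $r$-th root of a generator and resolve. Over a smooth dense open set $V^\circ\subset V$, this gives a smooth projective family $\widetilde X\to V^\circ$. The generator is a crepant birational invariant up to a scalar. So, after shrinking $V^\circ$, the varieties $\widetilde X_v$ with $v\in\Omega\cap V^\circ$ are birational to one another.

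For a smooth $d$-dimensional variety $F$, let $\mathbb T(F)\subset H^d(F,\ZZ)/\mathrm{torsion}$ be the smallest saturated Hodge substructure whose complexification contains $H^{d,0}(F)$. It lies in the primitive cohomology for any polarisation, so it is polarised by the cup product, up to a sign depending on $d$. Pull-back by a birational morphism is a split injective Hodge isometry which is bijective on $H^{d,0}$. Hence $\mathbb T(F)$, as a polarised integral Hodge structure, is a birational invariant.

Let $\mathbb T$ be the common value of $\mathbb T(\widetilde X_v)$ for $v\in\Omega\cap V^\circ$. Let $\mathbb H$ be the variation of Hodge structure on the primitive cohomology of $\widetilde X\to V^\circ$ in degree $d$. For each such $v$ we have an isometric embedding of Hodge structures $\mathbb T\to\mathbb H_v$. It is an integral Hodge class in $\Hom(\mathbb T,\mathbb H)_v$, whose self-intersection is the rank of $\mathbb T$.

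By \cite[Theorem 1.1]{CDK95}, the integral Hodge classes of bounded self-intersection in a polarised variation form an algebraic variety which is finite over the base. Being an isometric embedding is a locally constant condition on this variety. Since $\Omega$ is dense, a component consisting of isometric embeddings dominates $V^\circ$. So, after an alteration and a further shrinking, there is an injective morphism from the constant variation $\mathbb T$ to $\mathbb H$. Comparing ranks, we find $F^d\mathbb H=\mathbb T^{d,0}\otimes\OO_{V^\circ}$.

The moduli b-divisor commutes with alterations. After a further alteration, it descends to $V$ and its line bundle is a direct summand of the canonical extension of $F^d\mathbb H$; see \cite[Lemma 5.2]{Amb04} and \cite[Proposition 3.1 and proof of Theorem 3.3]{Amb05}. This extension is a trivial vector bundle, so its direct summands are trivial.
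\end{proof}

\begin{proposition}\label{prop_dense}
Let $f\colon(X,B)\to V$ be a family of sources, and let $(F,B_F)$ be a log canonical pair with $K_F+B_F$ semi-ample and with ample model $Y_0$. Suppose that for each $v$ in a Zariski dense set $\Omega\subset V$ we are given a crepant birational map $F\dashrightarrow X_v$, inducing $\psi_v\colon Y_0\to Y_v$. Then $f$ is split after a surjective base change from a smooth variety. Moreover, the isomorphism $Y_0\times V\cong Y$ can be chosen to restrict to the given $\psi_v$ over a dense set of points.
\end{proposition}

\begin{proof}
We may assume that $\Omega$ is countable. The $\psi_v$ preserve the numerical classes of the polarisations, so they are points of an Isom scheme of finite type over $V$. Choose a component of their closure which dominates $V$, and replace $V$ by a smooth projective model of it. We may then assume that $Y|_U=Y_0\times U$ for a dense open set $U\supset\Omega$, and that every $\psi_v$ is the identity.

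Let $B_0$ be the discriminant of $(F,B_F)\to Y_0$. Discriminants are crepant birational invariants, and they commute with restriction to a general fibre. So $B_Y|_{Y_v}=B_0$ for a dense set of $v$. After shrinking $U$, it follows that $B_Y|_U=B_0\times U$.

We may assume that the high resolution $Y'$ of \S~\ref{s_comparison} maps to $Y_0$. Let $y\in Y_0$ be very general. The fibre $Y'_y$ is birational to $V$, and $\mathbf J_{Y'}|_{Y'_y}$ is the moduli divisor of the restriction of $c$ over $Y'_y$. Since $\Omega$ is countable, each map $F\dashrightarrow X_v$ with $v\in\Omega$ restricts to a crepant birational map between the fibres over $y$. Lemma~\ref{lem_hodge} gives $\mathbf J_{Y'}|_{Y'_y}\simq0$. Therefore, if $\Delta=B_Y+D$ is any general boundary, no component of $D$ dominates $Y_0$.

It follows that our identification makes $(Y,\Delta)$ a product of pairs over a dense open subset of $V$. By Lemma~\ref{lem_boundary}(2), we can choose $\Delta$ so that $(Y,\Delta)$ is stable near any given point of $V$. By Theorem~\ref{thm_stable}(1), the identification extends to an isomorphism $Y\cong Y_0\times V$. The same choices of $\Delta$ show that $B_Y$ has no components vertical over $V$, so $B_Y=B_0\times V$. As $D$ does not dominate $Y_0$, we have $D=D_0\times V$. Hence $L\simq K_{Y/V}+\Delta$ is the pull-back of $K_{Y_0}+B_0+D_0$.
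\end{proof}

\subsection{The Iitaka dimension of the moduli part}

\begin{definition}\label{def_var}
The {\bf variation} of a pair over $\ol{\CC(Z)}$ is the least transcendence degree over $\CC$ of an algebraically closed subfield over which some crepant birational pair is defined. For a good $(*)$-model or a normal good family, $\var(X/Z,B)$ is the variation of the geometric generic fibre, and $\svar(X/Z,B)$ is the variation of its source.
\end{definition}

The source is a crepant birational invariant by \cite{Kol16}. So $\svar$ is well defined and $\svar\leq\var$. A klt pair is its own source.

\begin{proof}[Proof of Theorem~\ref{thm_var}]
By \eqref{eq_cover} and Lemma~\ref{lem_par}, we may assume that $f$ is a normal good family, and we are free to alter $Z$. We have $\kappa(X/Z,B)=k$, and $\kappa(M)=\nu(M)$ by Theorem~\ref{thm_abundant}. We use the notation of Proposition~\ref{prop_compare}. Let $Z\to T$ be the contraction defined by the semi-ample divisor $\lambda_m$.

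{\bf Step 1.} We show that $f$ is split over a general fibre $W$ of $Z\to T$.

On $W$ we have $0\equiv\ol\lambda_{1,m}+G_1$, where the first summand is nef and the second is effective. Hence $G_1$ is disjoint from $W$, and $W$ maps to a point of $T_1$. So $\ol\EE_{1,m}|_W=\EE_m|_W$. Both $Y_W$ and $\ol Y_{1,W}$ are subvarieties of $\PP(\EE_m|_W)$, and they agree over $U_1\cap W$. They are therefore equal as polarised varieties, and the second is a product. The same argument applies to the geometric generic fibre of $Z\to T$.

{\bf Step 2.} We show that $\kappa(L)=k+\kappa(\lambda_m)$.

Step 1 and easy addition give $\kappa(L)\leq k+\dim T$. For the converse, apply \eqref{eq_abundant} to $L$, and let $G\subset Y$ be the image of a general fibre of $h$. Then $\dim G=\dim Y-\kappa(L)$ and $L|_G\equiv0$, so $G$ is finite over $Z$. If $\dim G>0$, let $\Gamma\subset G$ be a general complete intersection curve. It passes through a general point of $Y$. Proposition~\ref{prop_curve}(1) applies to the base change of $f$ to the normalisation of $\Gamma$, and gives $g^*\lambda_m\cdot\Gamma=0$. So $g(G)$ lies in a general fibre of $Z\to T$. Hence $\dim G\leq\dim Z-\dim T$, that is, $\kappa(L)\geq k+\dim T$.

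{\bf Step 3.} We show that $\kappa(\lambda_m)=\var(X/Z,B)$ for a family of sources.

By spreading out, after an alteration there is a contraction $Z\to Z_1$, with $\dim Z_1=\var(X/Z,B)$, such that over a general fibre $W_1$ of this contraction the general fibres of $f$ are crepant birational to one another. By Proposition~\ref{prop_dense} we have $\lambda_m|_{W_1}\equiv0$. So $\kappa(\lambda_m)\leq\var(X/Z,B)$.

For the converse we may assume that $\dim T<\dim Z$. Put $K_0=\ol{\CC(T)}\subset K=\ol{\CC(Z)}$, and let $W$ be the geometric generic fibre of $Z\to T$, a variety over $K_0$. Let $w\in W(K_0)$ be general, and let $\eta\in W(K)$ be the tautological point. They lie on an irreducible curve in $W_K$. By Step 1, $L$ is not big on the family over the normalisation of this curve. By Proposition~\ref{prop_curve}(2), applied over $K$, the normal fibres over $\eta$ and $w$ are crepant birational. The first is the geometric generic fibre of $f$, and the second is defined over $K_0$. So $\var(X/Z,B)\leq\dim T$.

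{\bf Step 4.} We conclude.

On a dlt modification of $(X,B)$, let $S$ be a stratum which is minimal among those dominating $Y$. Over its Stein factorisation, $S\to Z$ is a family of sources. Its geometric generic fibre is the source of that of $f$, and has Kodaira dimension $k$. Its moduli part is the pull-back of $L$ by the surjection $S\to Y$. Steps 2 and 3 for this family give $\kappa(L)=k+\svar(X/Z,B)$. Step 2 for $f$ then gives $\kappa(\lambda_m)=\svar(X/Z,B)$.
\end{proof}

\section{Semi-ampleness modulo $p$}

\subsection{Chains of trivial curves}

\begin{proposition}\label{prop_class}
Let $f\colon(X,B)\to Z$ be a good family. Then $M$ is numerically trivial on the Zariski closure of every $M$-equivalence class.
\end{proposition}

\begin{proof}
{\bf Step 1.} We show that $I$ is constant on every irreducible curve $C\subset X$ with $M\cdot C=0$.

Apply Lemma~\ref{lem_reduction} to $C$. We get a family of sources over a curve $C'$, and an $L'$-trivial section $\sigma$ of $Y'$ which is not contained in $c'(\Nklt(X',B'))$. By Proposition~\ref{prop_curve}, after a finite base change, this family is crepant birational to $(F,B_F)\times C'$ over $Y'=Y_0\times C'$. Being $L'$-trivial, $\sigma$ is a constant section $\{y_0\}\times C'$. By Lemma~\ref{lem_I}, we have $I(\sigma(t))=I(F,B_F,y_0)$ for every $t\in C'$.

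{\bf Step 2.} We show that $M|_V\equiv0$ whenever $I$ is constant on a dense subset of a subvariety $V$.

Apply Lemma~\ref{lem_reduction} to $V$. We get a family of sources over $V'$ and a section $\sigma$. For general $v\in V'$, the fibre $X'_v$ is normal and $\sigma(v)$ is not in the image of its non-klt locus. So $I(\sigma(v))$ is the class of $(X'_v,B'_v,\sigma(v))$ itself. Thus there are a pointed pair $(F,B_F,y_0)$ and, for a dense set of $v$, crepant birational maps $F\dashrightarrow X'_v$ with $\psi_v(y_0)=\sigma(v)$.

By Proposition~\ref{prop_dense}, after a surjective base change the family is split, and $\sigma$ agrees with the constant section $y_0$ on a dense set, hence everywhere. So $\sigma^*L'\simq0$ and $M|_V\equiv0$.

By Step 1, $I$ is constant on each equivalence class. Step 2 therefore applies to every component of its closure.
\end{proof}

\subsection{Spreading out}

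\begin{proposition}\label{prop_spread}
Let $N$ be a nef $\QQ$-line bundle on a reduced complex projective scheme $X$. Assume that $N$ is abundant on every subvariety, and that $N$ is numerically trivial on the closure of every $N$-equivalence class. Then $N$-equivalence is a closed subset of $X\times X$, and $N$ is semi-ample modulo $p$.
\end{proposition}

\begin{proof}
{\bf Step 1.} We describe the $N$-trivial curves by finitely many data.

For a subvariety $V\subset X$, choose $\pi\colon V'\to V$, $h\colon V'\to P$ and $N_P$ as in \eqref{eq_abundant}. If $N|_V$ is big, take $h$ to be the identity. Write $N_P\simq A_P+E_P$ with $A_P$ ample and $E_P\geq0$. Choose a closed subset $V^-\subsetneq V$ which contains $\pi(h^{-1}(E_P))$ and outside which $\pi$ is an isomorphism. If $\dim P<\dim V$, enlarge $V^-$ so that $\pi^{-1}(V^-)$ surjects onto $P$.

Start with the components of $X$. For each subvariety $V$ obtained, add the components of $V^-$. This process yields a finite set $\mathcal V$ of subvarieties. For each of the finitely many closed sets $W$ which are unions of members of $\mathcal V$, put
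\[
R_W\coloneqq\bigcup_{V\in\mathcal V,\ V\subset W}(\pi\times\pi)(V'\times_PV')\ \subset\ W\times W .
\]
This relation is closed, reflexive and symmetric. It has two further properties.
\begin{enumerate}
\item[(a)] Two points related by $R_W$ are joined by a chain of $N$-trivial curves in $W$ of bounded length. Indeed, the fibres of $h$ are connected and have a bounded number of components.
\item[(b)] Every irreducible curve $C\subset W$ has $N\cdot C\geq0$, and equality implies $C\times C\subset R_W$. Indeed, take a member $V\subset W$ of $\mathcal V$ of least dimension containing $C$. Then $C\not\subset V^-$. So $N\cdot C>0$ unless $h$ contracts the strict transform of $C$.
\end{enumerate}
In particular, $R_W$ generates $N|_W$-equivalence.

{\bf Step 2.} We show that the iterates $R_W^n$ of this relation stabilise.

Let $x\in W$, and let $\Omega$ be the closure of its class in $X$. Since $N|_\Omega\equiv0$, the class of $x$ in $W$ is the connected component of $\Omega\cap W$ through $x$. So it is closed. It is also the increasing union of the closed sets $R^n_W(x)$. As $\CC$ is uncountable, it equals one of them.

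The constructible sets $\{x: R_W^n(x)=R_W^{n+1}(x)\}$ thus increase with $n$ and cover $W(\CC)$. By uncountability and Noetherian induction, one of them is all of $W$. Hence $R_W^n=R_W^{n+1}$ for some $n$. For $W=X$, this proves the first claim.

{\bf Step 3.} We reduce modulo $p$.

Spread out all these data over a finitely generated ring $A$. After shrinking $\Spec A$, the following persist on every geometric fibre:
\begin{itemize}
\item the integrality of the $V$, and the smoothness and integrality of the $V'$ and $P$;
\item the stated properties of $\pi$, $h$ and $V^-$, including the connectedness of the fibres of $h$;
\item the ampleness of $A_P$ and the $\QQ$-linear equivalences; and
\item the equalities of closed sets $R_W^n=R_W^{n+1}$.
\end{itemize}
Fix the geometric fibre over a closed point, and keep the same notation for it. The proofs of (a) and (b) apply to this fibre. So $N$ is nef, and for every $W$ the relation of $N|_W$-equivalence is bounded and equal to the closed set $R_W^n$.

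We prove by induction on $\dim W$ that $N|_W$ is semi-ample; this is clear in dimension $0$. By Theorem~\ref{thm_keel}(2), it suffices to show that $\pi^*N$ is semi-ample on $V'$ for each component $V$ of $W$. By induction, $N$ is semi-ample on $V^-$, and hence on $\pi^{-1}(V^-)$. If $P=V'$, this set contains $E_P$, and Theorem~\ref{thm_keel}(1) applies. Otherwise, some component of $\pi^{-1}(V^-)$ surjects onto the smooth variety $P$. Then $N_P$ is semi-ample, and so is $\pi^*N\simq h^*N_P$.
\end{proof}

\begin{theorem}\label{thm_modp}
Let $f\colon(X,B)\to Z$ be a projective locally stable family over a reduced projective base, and assume that $M=K_{X/Z}+B$ is $f$-semi-ample. Then $M$ is abundant on every subvariety, $M$-equivalence is closed, and $M$ is semi-ample modulo $p$.
\end{theorem}

\begin{proof}
Combine Theorem~\ref{thm_abundant} with Propositions~\ref{prop_class} and~\ref{prop_spread}.
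\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $s\colon X_W\to X$ be the Galois cover in \eqref{eq_cover}. Item (1) follows from Corollary~\ref{cor_FS} and Theorem~\ref{thm_abundant} for $X_W\to W$.

Since $s$ is a quotient by a finite group, a chain of $M$-trivial curves starting at $s(x)$ lifts to a chain of $M_W$-trivial curves starting at $x$. So each $M$-equivalence class is the image of an $M_W$-equivalence class. By Proposition~\ref{prop_class}, $M$ is numerically trivial on its closure. Proposition~\ref{prop_spread} now gives (2) and (3). Item (4) follows from Theorem~\ref{thm_base}.

For (5) we may replace $f$ by $f_W$. Then $(X,B)$ is klt, and so is $(Y,\Delta)$ for a general boundary $\Delta$. If $L$ is not big, it is semi-ample by Proposition~\ref{prop_curve}(1). If $L$ is big, then it is big on every horizontal subvariety by Lemma~\ref{lem_key}. It is also nef and ample on the fibres, so it is ample by the Nakai--Moishezon criterion.
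\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_fol}]
By \cite[Theorem 3.10 and Proposition 3.6]{ACSS}, the pull-back of $K_{\mathcal F}+B$ to some birational model is the moduli part of an equidimensional fibration with Property $(*)$. It is nef, and by assumption it is semi-ample on the general fibre. By \cite[Lemma 2.6]{FS} it is relatively semi-ample, so the fibration is a good $(*)$-model. Items (1) and (3) of Theorem~\ref{thm_main} descend along a birational morphism onto a normal variety.
\end{proof}

\section{Examples}

\begin{example}\label{ex_det}
Items (1) and (2) of Conjecture~\ref{conj} fail without local stability. Let $C$ be a hyperelliptic curve of genus at least $2$. Let $\mu_2$ act on $C\times\PP^1$ by the hyperelliptic involution and by $t\mapsto-t$. Put
\[
f\colon X\coloneqq(C\times\PP^1)/\mu_2\longrightarrow Z\coloneqq\PP^1/\mu_2\cong\PP^1,
\]
and let $B$ be the sum of the reduced fibres over $0$ and $\infty$. The quotient map is \'etale in codimension $1$. So $f$ is a good $(*)$-model, and $M$ pulls back to $K_C$. Taking invariants gives
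\[
f_*\OO_X(mM)\cong\OO_{\PP^1}^{\oplus a_m}\oplus\OO_{\PP^1}(-1)^{\oplus b_m},
\]
where $a_m$ and $b_m$ are the dimensions of the invariant and anti-invariant parts of $H^0(C,mK_C)$. For $m\geq3$ both are positive, because $mK_C$ is very ample. Hence $\deg\lambda_m=-b_m<0$. For every $\epsilon>0$, the divisor $M+\epsilon f^*\lambda_m$ is negative on the images of the curves $\{x\}\times\PP^1$, so it is not even pseudo-effective. On the other hand, $\Lambda_m=0$. The example also shows that $\lambda_m$ should be replaced by $\Lambda_m$ in \cite[Corollary 4.9]{FS}.
\end{example}

\begin{example}[cf.\ \cite{BFPT}]\label{ex_var}
Item (3) of Conjecture~\ref{conj} fails for plt fibres. Take a Lefschetz pencil of hyperplane sections of a smooth quartic fourfold, with base locus a smooth quartic surface $S$. Let $f\colon X\to\PP^1$ be the blow-up of $S$, with exceptional divisor $B$. The fibres are quartic threefolds with at most one node, which lies off $S$. So $f$ is locally stable. If $H$ is the hyperplane class, then
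\[
M=(-2H+B)+2(H-B)+B=0 .
\]
The local monodromies on $H^3$ have infinite order, so the pencil is not isotrivial. Birational smooth quartic threefolds are isomorphic \cite{IM71}, hence $\var(X/\PP^1,B)=1>\kappa(M)$. The source is the fixed surface $S$, in agreement with Theorem~\ref{thm_var}.
\end{example}

\begin{example}\label{ex_keel}
Let $C$ be a curve of genus at least $2$. Keel \cite[\S~3]{Kee99} showed that $M$ is not semi-ample for $(C\times C,\text{diagonal})\to C$, nor for the universal stable curve of genus at least $3$. So both hypotheses in Theorem~\ref{thm_main}(5) are needed. A variant of his computation shows that the quotient by $M$-equivalence may fail to exist over $\CC$.

Let $X$ be the blow-up of the small diagonal of $C^3$, with exceptional divisor $D\cong C\times\PP^1$. Let $f\colon X\to C^2$ be given by the first two projections, and let $B$ be the strict transform of $\Delta_{13}+\Delta_{23}$. This is a stable family of $2$-pointed curves, with
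\[
M=\mathrm{pr}_3^*K_C+\Delta_{13}+\Delta_{23}-D,
\]
where the diagonals are pulled back. On $D$, this divisor has degree $0$ on the curves $C\times\{u\}$ and degree $1$ on the curves $\{x\}\times\PP^1$.

A local coordinate $z$ on $C$ gives coordinates $z_3$, $t=z_1-z_3$ and $u=(z_2-z_3)/t$ on $X$, with $D=\{t=0\}$. A change of coordinate $w=\phi(z)$ replaces $t$ by $\phi't+O(t^2)$, and $u$ by
\[
u+u(u-1)\frac{\phi''}{2\phi'}\,t+O(t^2).
\]
Let $h=h_0(u)+a_z(z_3,u)\,t+O(t^2)$ be a holomorphic function near $C\times\{u_0\}$, with $u_0\in\CC$. Comparing its expansions in the two charts gives
\[
a_z\,dz-a_w\,dw=\tfrac12u(u-1)h_0'(u)\,d\log\phi' .
\]
The cocycle $d\log\phi'$ represents a non-zero multiple of $c_1(K_C)\neq0$ in $H^1(C,K_C)$. So $h_0$ is constant. Thus any holomorphic map which contracts $C\times\{u_0\}$ contracts all of $D$ to a point, although $M|_D\not\equiv0$.
\end{example}

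\end{document}
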